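\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{problem}{Problem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\bm}{$b$-{\sc Matching}}
\newcommand{\dfc}{\operatorname{def}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}

\title{A $b$-{\sc Matching} algorithm on general graphs that breaks the $nm$ barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give a deterministic algorithm that solves \bm{} exactly, on every graph with $n$ vertices and $m$ edges, in time $m^{1+o(1)}\cdot(n^{2/3}+\log\|b\|_1)$.
For arbitrary capacities, the best previous bound was one maximum flow plus $\cO(nm)$ [Goldberg and Karzanov, Math.\ Program.'04], and the term $nm$ goes back to [Gabow, STOC'83].
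The recent almost-linear algorithms do not remove this term: those for flows ignore parity, and those for {\sc Maximum Matching} pay for every copy of an edge.
On sparse graphs, the running time drops from $n^2$ to $n^{5/3+o(1)}$.
If the edges also have capacities, we obtain $m^{1+o(1)}\cdot((nm)^{1/3}+\log\|b\|_1)$.

Our method resembles an idea that Ducoffe and Popa used on graphs of bounded split-width.
The value of one side of a split is, up to rounding, a piecewise linear function of the capacity that crosses the split, and so a small gadget can stand for that side however large the capacities are.
We work with the odd cuts of an arbitrary graph, where only the first crossing unit is special.
Since these cuts are not known in advance, we put a gadget on every edge and learn its parameter with minimum-cost flows.
\end{abstract}

\section{Introduction}\label{sec:intro}

In the \bm{} problem, every vertex $v$ of a graph has an integer capacity $b_v$, written in binary.
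We must choose as many edges as possible, with repetitions, so that each $v$ is covered at most $b_v$ times.
The problem contains two classical ones.
It is {\sc Maximum Matching} if all capacities equal one, and it is equivalent to {\sc Maximum Flow} if the graph is bipartite.
Both special cases can now be solved in almost-linear time~\cite{BCK+23,CKL+22,OAI26}.
Their common generalization has stayed at $nm$ time, up to logarithmic factors, since 1983~\cite{Gab83}.
For flows, the corresponding barrier was broken by Goldberg and Rao in 1998~\cite{GoR98}.
Can it be broken when large capacities and odd cycles are present together?
We show that it can.

\subsection{Related work}

\paragraph{\sc Large capacities.}
Gabow~\cite{Gab83} solved \bm{} in $\cO(nm\log n)$ time.
Anstee~\cite{Ans87} showed that a rounded maximum flow is only $\cO(n)$ augmentations away from the optimum.
Goldberg and Karzanov~\cite{GoK04} followed this plan to get the cost of one maximum flow plus $\cO(nm)$, which is the best bound we know of.
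A faster flow algorithm does not improve it, since the $nm$ term comes from the augmentations.
Ahn and Guha~\cite{AhG14} compute a $(1-\varepsilon)$-approximation in near-linear time for fixed $\varepsilon$.
Their error is proportional to the optimum, which can be much larger than the error $\cO(n)$ of a rounded flow.

\paragraph{\sc Small capacities.}
There are faster algorithms whose running time depends polynomially on $\|b\|_1$~\cite{Gab83,GaS13,GoK04}.
In 2026, the $\cO(m\sqrt n)$ bound for {\sc Maximum Matching}~\cite{MiV80} was improved to randomized $m^{1+o(1)}$ time by OpenAI~\cite{OAI26}, and independently to randomized $n^{2+o(1)}$ time by Li, Li and Zhang~\cite{LLZ26}.
These preprints also treat, respectively, $f$-factors of simple graphs and skew-symmetric flows with unit capacities.
Neither covers \bm{}.
Even after a flow has been rounded, the weight of an edge may have to change by $\Theta(n)$, and listing that many copies of each edge brings us back to $nm$.
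We use neither result.

\paragraph{\sc Marker vertices.}
Ducoffe and Popa~\cite{DuP18} solved \bm{} in quasi linear time on graphs of bounded split-width.
They study the optimum $\mu(t)$ as a function of the capacity $t$ of one marker vertex.
They prove that $\mu$ grows with slope $1$ up to some breakpoint $c_1$, then by one unit every two steps, and then stays constant.
The breakpoints are found by binary search, and a whole side of a split is replaced by a gadget on three vertices.
Their method needs a tree of splits, and they do not address the complexity on general graphs.

\subsection{Contributions}

Call a set of vertices {\em odd} if its total capacity is odd.
The function $\mu$ shows what a flow algorithm misses about such a set.
Take a triangle with unit capacities, joined to a marker vertex.
Then $\mu(0),\dots,\mu(3)$ equal $1,2,2,3$, so $c_1=1$, whereas the fractional optimum is $(3+t)/2$.
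The fractional relaxation sees the average slope $1/2$, but it does not see that the first unit across the cut is worth a whole edge.
By the Tutte--Berge formula, these first units account for the entire integrality gap.
There are two obstacles to restoring them with gadgets.
\begin{itemize}
\item The relevant odd cuts are unknown. There are exponentially many candidates, they cross each other, and they need not be splits.
\item Repairing the cuts one after the other costs one graph search each, hence $nm$ in total.
\end{itemize}

\paragraph{Our approach.}
Like~\cite{DuP18}, we use a marker vertex, a binary search on its capacity, and a summary of a large capacity by a short concave profile.
We attach the profiles to edges rather than to cuts.
An edge earns a reward on its first unit of weight, governed by a {\em price}, and earns nothing on the remaining units.
For fixed prices, the best fractional solution can be computed with minimum-cost flows.
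We then look for many disjoint odd sets with less than one unit leaving them, and we raise the prices on all their cuts at once.

The analysis rests on one observation.
However large an integral solution is, a spanning forest of its support already crosses every odd cut.
Hence only $n$ first units have to be learned.
After about $(n/\Gamma)^2$ rounds, the odd cuts lack only about $\Gamma$ units in total.
We then freeze all but a constant part of each edge, round what is left, and finish with about $\Gamma$ augmentations.
The two costs balance at $\Gamma=n^{2/3}$.

The price update is a form of multiplicative weights~\cite{AHK12}.
Ahn and Guha~\cite{AhG14} already combined multiplicative weights with Gomory--Hu trees for approximate \bm{}, and Chen, Sidford and Tu~\cite{CST25} used entropy regularization for matchings in general graphs.
The difference here is that the degree constraints are enforced exactly, by flows, and that only first units are regularized.
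This makes the error additive and independent of $b$.

\paragraph{\sc Results.}
We solve \bm{} in deterministic $m^{1+o(1)}\cdot(n^{2/3}+\log\|b\|_1)$ time (Theorem~\ref{thm:main}).
The term $\log\|b\|_1$ comes from a single maximum flow, so the $\cO(nm)$ overhead of~\cite{GoK04} is reduced by a factor $n^{1/3-o(1)}$ at every density.
With capacities on the edges as well, the overhead is $m^{4/3+o(1)}n^{1/3}$ (Corollary~\ref{cor:cap}).
This is polynomially smaller than $nm$ whenever $m\le n^{2-\Omega(1)}$.

\bigskip
Section~\ref{sec:prelim} fixes the notation and states the results that we quote.
Section~\ref{sec:prices} defines the edge profiles and bounds the number of price updates.
The algorithm is assembled in Section~\ref{sec:algo}, and Section~\ref{sec:open} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

The input graph $G=(V,E)$ is simple and connected, with $n\ge2$ vertices and $m$ edges.
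For a vector $x$ and a set $S$ of coordinates, we write $x(S)=\sum_{s\in S}x_s$.
The set of edges with both ends in $K\subseteq V$ is $E[K]$.
A number is {\em polynomially bounded} if it is at most a fixed power of $n$.
A vector is {\em $N$-integral} if all its entries are multiples of $1/N$.
We work on a word RAM with words of $\cO(\log(n+\|b\|_1))$ bits.

\subsection*{Matching problems}

Let $b:V\to\mathbb N$.
A {\em $b$-matching} is a vector $x\in\mathbb N^E$ such that, for every $v$, the total weight $\deg_x(v)$ of the edges at $v$ is at most $b_v$.
Its {\em size} is $x(E)$.
The largest size is denoted by $\nu(G,b)$, or simply $\nu$.

\begin{center}\fbox{\begin{minipage}{.95\linewidth}
\begin{problem}[\bm]\
\begin{description}
\item[Input:] A graph $G=(V,E)$ and capacities $b:V\to\mathbb N$.
\item[Output:] A $b$-matching of size $\nu(G,b)$.
\end{description}
\end{problem}
\end{minipage}}\end{center}

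In {\sc Capacitated} \bm{}, we are also given $c:E\to\mathbb N$, and we require $x\le c$.

\begin{lemma}[Tutte--Berge formula, {\cite[Chapter 31]{Sch03}}]\label{lem:tb}
The value $\nu(G,b)$ is the minimum, over $A\subseteq V$, of $b(A)+\sum_K\lfloor b(K)/2\rfloor$, where $K$ ranges over the components of $G-A$ with at least two vertices.
\end{lemma}

The next two statements are the augmenting path and blocking flow algorithms of Goldberg and Karzanov, applied to the skew-symmetric network of a $b$-matching instance.

\begin{lemma}[\cite{GoK04}]\label{lem:gk}\
\begin{enumerate}
\item[(i)] Given a $b$-matching, in $\cO(m)$ time we can either certify that it is maximum or increase its size by one. Every edge weight and every degree changes by at most $2$.
\item[(ii)] \bm{} can be solved in $\cO(\sqrt{\|b\|_1}\cdot(m+\|b\|_1))$ time.
\end{enumerate}
\end{lemma}

\subsection*{Flows and cuts}

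\begin{lemma}[\cite{BCK+23}]\label{lem:flow}
In a network with $M$ arcs whose demands, capacities and costs are integers bounded by a fixed power of $M$, an integral minimum-cost flow can be computed in deterministic $M^{1+o(1)}$ time.
A maximum flow with integer capacities at most $U$ can be computed in deterministic $M^{1+o(1)}\log U$ time.
\end{lemma}

Deleting an edge $aa'$ from a tree $T$ splits the vertices in two sides, which form the {\em fundamental cut} of $aa'$.
A tree $T$ on the vertices of a weighted graph is a {\em Gomory--Hu tree} if, for every edge $aa'$ of $T$, this cut is a minimum $a$--$a'$ cut of the graph.

\begin{lemma}\label{lem:gh}
Consider a connected graph with at most $M$ edges and positive integer weights bounded by a fixed power of $M$.
\begin{enumerate}
\item[(i)] {\rm\cite{AKL+25}} A Gomory--Hu tree can be computed in deterministic $M^{1+o(1)}$ time.
\item[(ii)] {\rm\cite{PaR82}} Let $Z$ be a nonempty set of vertices of even cardinality. Among the cuts that split $Z$ in two parts of odd cardinality, one of minimum weight is a fundamental cut of this tree.
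\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:sparse}
Let $x\ge0$ be an $N$-integral weight vector on a graph with $n'$ vertices and $M\ge n'-1$ edges.
Each of the following vectors can be computed in $\cO(M\log n')$ time.
\begin{enumerate}
\item[(i)] {\rm\cite{NaI92}} An $N$-integral vector $0\le u\le x$, of total weight at most $n'-1$, such that the $u$-weight of every cut is at least the minimum of $1$ and its $x$-weight.
\item[(ii)] {\rm(Cycle cancelling with dynamic trees~\cite{SlT83})} If the graph is bipartite, a nonnegative vector that has the same degrees as $x$ and whose support is a forest.
\end{enumerate}
\end{lemma}

\subsection*{The marker vertex}

Let $H$ be obtained from $G$ by adding a {\em marker vertex} $r$ adjacent to all of $V$.
It has $\bar m=m+n$ edges.
For $K\subseteq V$, let $\partial K$ be the set of edges of $H$ with exactly one end in $K$.
For an integer $\tau\ge0$, we define
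\[
Q_\tau=\{x\in\mathbb R_{\ge0}^{E(H)}\ :\ x(\partial\{v\})=b_v\text{ for all }v\in V,\ \ x(E)=\tau\}.
\]
Given the other equations, $x(E)=\tau$ says that $r$ has degree $b_r:=\|b\|_1-2\tau$.
The edges at $r$ carry the unused capacities, so $Q_\tau$ has an integral point if and only if $\tau\le\nu$.
In the terms of~\cite{DuP18}, the first breakpoint of the marker $r$ is $c_1=\|b\|_1-2\nu$.

The {\em double cover} of a graph has two vertices $v',v''$ for each vertex $v$, and two edges $u'v'',v'u''$ for each edge $uv$.
A weight vector is {\em lifted} by copying each entry twice, and a vector on the double cover is {\em projected} by averaging the two copies.
Thus $Q_\tau$ is the projection of a transportation polytope on the double cover of $H$, in which $v'$ has supply $b_v$ and $v''$ has demand $b_v$ for every $v\in V\cup\{r\}$.

\begin{definition}\label{def:defect}
A set $K\subseteq V$ is {\em odd} if $b(K)$ is odd.
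A {\em deficient family} for a vector $x\ge0$ on $E(H)$ is a family $\cK$ of pairwise disjoint odd sets with $x(\partial K)<1$ for all $K\in\cK$.
Its {\em deficit} is $\sum_{K\in\cK}(1-x(\partial K))$.
The {\em defect} $\dfc(x)$ is the largest deficit of such a family, the empty family being allowed.
\end{definition}

We fix an integer $\rho$, with $1\le\rho\le n$, such that $G$ has at most $\rho$ pairwise disjoint odd sets that are connected and have at least two vertices.
The choice $\rho=n$ is always valid, and it is the one needed for our main bound.
A smaller value is used in Corollary~\ref{cor:cap}.

\begin{lemma}\label{lem:basic}\
\begin{enumerate}
\item[(i)] A deficient family for a point $x\in Q_\tau$ has at most $\rho$ members.
\item[(ii)] If $\tau\le\nu$, then there are $x^*\in Q_\tau$ and a set $F$ of at most $n$ edges of $H$ such that $x^*_e\ge1$ for all $e\in F$, and $F\cap\partial K\ne\emptyset$ for every odd set $K$.
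\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $K$ is a member, then $G[K]$ has an odd component $K_0$, and $\partial K_0\subseteq\partial K$.
This component is not a single vertex $v$, since otherwise $x(\partial K_0)=b_v\ge1$.

(ii) Let $x^*$ be an integral point of $Q_\tau$, and let $F$ be a maximal forest in its support.
We have $b(K)=2x^*(E[K])+x^*(\partial K)$.
So, if $K$ is odd, the support of $x^*$ meets $\partial K$, and therefore $F$ does.
\end{proof}

\section{Changing the prices of the edges}\label{sec:prices}

In this section $\tau$ is fixed and $Q_\tau$ is nonempty.
We show that if $\tau\le\nu$, then families of large deficit can only be found a limited number of times (Proposition~\ref{prop:rounds}).

\begin{definition}\label{def:profile}
Let $p\ge0$ be a vector of {\em prices} on $E(H)$.
For every edge $e$, let
\[
h_e(u)=p_eu-u\ln(\bar m u)+u\quad(0\le u\le1),\qquad a_e=\min\{1,\exp(p_e)/\bar m\},
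\]
with $h_e(0)=0$.
The {\em profile} of $e$ is the function $g_e(\xi)=h_e(\min\{\xi,a_e\})$, for $\xi\ge0$.
We set $\Phi(p)=\max_{x\in Q_\tau}\sum_eg_e(x_e)$.
A point $x\in Q_\tau$ is {\em good for $p$} if $\sum_eg_e(x_e)\ge\Phi(p)-1/(8\bar m)$.
\end{definition}

The function $h_e$ is strictly concave, and its maximum on $[0,1]$ is at $a_e$.
Hence $g_e(\xi)$ is the maximum of $h_e$ on $[0,\min\{\xi,1\}]$.
It is concave, nondecreasing, and constant after the first unit.
Define the polytope
\[
\cU=\{u\in[0,1]^{E(H)}\ :\ u\le x\text{ for some }x\in Q_\tau\},
\]
and let $h_p(u)=\sum_eh_e(u_e)$.
Then $\Phi(p)=\max_{u\in\cU}h_p(u)$, and the maximum is attained at a unique point $u^p$.
We write $\KL(u\|v)=\sum_e\big(u_e\ln(u_e/v_e)-u_e+v_e\big)$, where a term with $u_e=0$ equals $v_e$.

\begin{lemma}\label{lem:kl}
For every $u\in\cU$, we have $h_p(u)\le\Phi(p)-\KL(u\|u^p)$.
\end{lemma}

\begin{proof}
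Let $v=u^p$.
If $v_e=0<u_e$ for some $e$, then the derivative of $h_p$ at $v$ in the direction $u-v$ is $+\infty$, against the optimality of $v$.
So we may ignore the coordinates with $v_e=0$.
On the others, $h_e'(v_e)=p_e-\ln(\bar mv_e)$, and a direct computation gives
\[
h_p(u)=h_p(v)+\sum_eh_e'(v_e)(u_e-v_e)-\KL(u\|v).
\]
The middle term is nonpositive, because $v$ is optimal and $\cU$ is convex.
\end{proof}

\begin{lemma}\label{lem:smooth}\
\begin{enumerate}
\item[(i)] For every $d\ge0$, we have $\Phi(p+d)\le\Phi(p)+\sum_eu^p_e(\exp(d_e)-1)$.
\item[(ii)] If $x$ is good for $p$ and $y\in[0,2]^{E(H)}$, then $y\cdot u^p\le y\cdot x+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Lemma~\ref{lem:kl}, every $u\in\cU$ satisfies $h_{p+d}(u)\le\Phi(p)+d\cdot u-\KL(u\|u^p)$.
Over all $u\ge0$, the expression $d\cdot u-\KL(u\|u^p)$ is largest for $u_e=u^p_e\exp(d_e)$.
There it equals $\sum_eu^p_e(\exp(d_e)-1)$.

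(ii) Let $u_e=\min\{x_e,a_e\}$.
Then $u\in\cU$ and $h_p(u)\ge\Phi(p)-1/(8\bar m)$, so $\KL(u\|u^p)\le1/(8\bar m)$.
The second derivative of $s\ln s$ is at least $1$ on $(0,1]$, and so $\KL(u\|u^p)\ge\frac12\|u-u^p\|_2^2$.
By Cauchy--Schwarz, $\|u-u^p\|_1\le1/2$.
Hence $y\cdot u^p\le y\cdot u+1\le y\cdot x+1$.
\end{proof}

Next, we compute good points.
Reducing convex costs to linear ones by successive approximation is classical (see, e.g.,~\cite{HoS90}).
We include a proof in order to get a deterministic almost-linear bound.

\begin{lemma}\label{lem:good}
Suppose that $\|b\|_1$ and the prices are polynomially bounded.
In $m^{1+o(1)}$ time, we can compute a point that is good for $p$ and $N$-integral, for some polynomially bounded $N\ge2\bar m$.
\end{lemma}

\begin{proof}
Let $\delta=1/(8\bar m)$ and $P=\max_ep_e$.
Give each of the two copies of $e$ in the double cover the objective $g_e/2$.
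Lifting preserves the objective, and projecting does not decrease it, by concavity.
So it suffices to solve the transportation problem within $\delta$.

We first restrict it to a grid.
Let $N_0\ge\bar m$ be an integer.
By concavity, $g_e$ varies by at most $g_e(1/N_0)\le(P+\ln N_0+1)/N_0$ on any interval of length $1/N_0$.
By the integrality of flow polytopes, there is an $N_0$-integral solution within $1/N_0$ of the optimal one in every coordinate.
For a polynomially bounded $N_0$, the restriction to $N_0$-integral solutions therefore costs at most $\delta/2$.
We multiply all flows by $N_0$.
We now have to maximize a separable concave function $\sum_\alpha\varphi_\alpha(f_\alpha)$ over the integral solutions $f$, where $0\le f_\alpha\le B:=N_0\|b\|_1$.
Let $f^*$ be an optimal one.

Start from any integral solution $f$, found with Lemma~\ref{lem:flow}, and repeat the following step.
For each arc $\alpha$, let $\Delta_\alpha(d)=\varphi_\alpha(f_\alpha+d)-\varphi_\alpha(f_\alpha)$.
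Let $\psi_\alpha$ be the piecewise linear interpolation of $\Delta_\alpha$ at those points of $\{0,\pm1,\pm2,\pm4,\dots\}$ that lie in $[-f_\alpha,B-f_\alpha]$.
It is concave, and $\psi_\alpha\le\Delta_\alpha$ on its domain.
For every nonzero integer $d\in[-f_\alpha,B-f_\alpha]$, there is an interpolation point $d'$ between $d/2$ and $d$.
By the concavity of $\psi_\alpha$, and then of $\Delta_\alpha$,
\[
\psi_\alpha(d/2)\ \ge\ \frac{d}{2d'}\,\Delta_\alpha(d')\ \ge\ \frac12\,\Delta_\alpha(d).
\]
Thus the circulation $(f^*-f)/2$ has a $\psi$-value of at least half the gap between $f$ and $f^*$.
Maximizing the $\psi$-value is a minimum-cost circulation problem with integer capacities, with one arc for each of the $\cO(\bar m\log n)$ linear pieces.
We compute an integral optimum and add it to $f$.

In order to apply Lemma~\ref{lem:flow}, we round the slopes to $\cO(\log n)$ bits.
The total capacity is polynomially bounded, so we can ensure that this changes the value of any circulation by at most $\delta/16$.
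One step then turns a gap $\gamma$ into a gap of at most $\gamma/2+\delta/8$.
The initial gap is at most $\bar m(P+1)$, and so $\cO(\log n)$ steps bring it below $\delta/2$.
We scale back and project, which gives an $N$-integral point for $N=2N_0$.
\end{proof}

Fix an integer $\Gamma\ge2$, and let $\eta=\Gamma/(8\rho)$.
Suppose that $x$ is good for $p$, and that $\cK$ is a deficient family for $x$ of deficit at least $\Gamma$.
The corresponding {\em price update} replaces $p$ by $p+\eta y$, where $y_e$ is the number of sets $K\in\cK$ with $e\in\partial K$.

\begin{proposition}\label{prop:rounds}
If $\tau\le\nu$, then every sequence of price updates that starts from $p=0$ has length at most
\[
J:=\left\lfloor 32\rho\,(1+n\ln\bar m)/\Gamma^2\right\rfloor.
\]
\end{proposition}

\begin{proof}
Let $F$ be as in Lemma~\ref{lem:basic}(ii), and consider $\Psi(p)=\Phi(p)-p(F)$.
The characteristic vector of $F$ belongs to $\cU$, and $h_e(1)\ge p_e-\ln\bar m$.
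Hence $\Psi(p)\ge-n\ln\bar m$ for all $p$.
For $p=0$, the maximum of each $h_e$ is $1/\bar m$, and so $\Psi(0)\le1$.
It remains to show that each update decreases $\Psi$ by at least $\Gamma^2/(32\rho)$.

Let $q=|\cK|$.
By Lemma~\ref{lem:basic}(i), we have $\Gamma\le q\le\rho$, and so $\eta\le1/8$.
The sets of $\cK$ are disjoint, so $y_e\le2$ for all $e$.
By the hypothesis on the deficit, $y\cdot x\le q-\Gamma$.
Lemma~\ref{lem:smooth}(ii) then gives $y\cdot u^p\le q-\Gamma+1\le q-\Gamma/2$.
We now use Lemma~\ref{lem:smooth}(i), together with $\exp(s)-1\le s+s^2$ for $0\le s\le1$, and $y_e^2\le2y_e$:
\[
\Phi(p+\eta y)-\Phi(p)\ \le\ (\eta+2\eta^2)\,y\cdot u^p\ \le\ \eta q-\frac{\eta\Gamma}2+2\eta^2\rho\ =\ \eta q-\frac{\Gamma^2}{32\rho}.
\]
On the other hand, $F$ meets $\partial K$ for each $K\in\cK$, so $p(F)$ increases by at least $\eta q$.
\end{proof}

\section{The algorithm}\label{sec:algo}

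Three more steps are needed before we can prove Theorem~\ref{thm:main}.
We must find families of large deficit, turn a point of small defect into a $b$-matching, and make the capacities polynomially bounded.

\subsection*{Finding a deficient family}

A Gomory--Hu tree gives one minimum odd cut, but we need many disjoint ones.
Its fundamental cuts are not enough, because those of small weight may all be nested.
We use the tree to localize the search instead.
Let $L=\lfloor\log_2(n+1)\rfloor+1$.

\begin{lemma}\label{lem:separate}
Let $x\ge0$ be an $N$-integral vector on $E(H)$, where $N\ge2\bar m$, and where $N$ and the entries of $x$ are polynomially bounded.
In $m^{1+o(1)}$ time, we can compute a deficient family for $x$ of deficit at least $(\dfc(x)-1)/L$.
\end{lemma}

\begin{proof}
Let $w_e=x_e+1/N$, so that all weights are positive.
An edge lies in at most two cuts of a disjoint family, and so $\dfc(w)\ge\dfc(x)-1$.
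A deficient family for $w$ is also one for $x$, with at least the same deficit.
Hence it suffices to find a family of deficit at least $\dfc(w)/L$ for $w$.

Compute a Gomory--Hu tree $T$ of $(H,w)$, and its centroid decomposition.
The only {\em piece} of level $1$ is $V(T)$.
Each piece $P$ has a centroid $z_P$, and the components of $T[P]-z_P$ are pieces of the next level, of size at most $|P|/2$.
There are at most $L$ levels, and the pieces of one level are disjoint.

We claim that every odd set $K$ contains an odd set $K'$ such that $w(\partial K')\le w(\partial K)$ and $z_P\in K'\subseteq P$ for some piece $P$.
Indeed, suppose that $K\subseteq P$, as holds for $P=V(T)$.
If $z_P\in K$, we are done.
Otherwise, some component $S$ of $T-z_P$ is such that $K\cap S$ is odd.
Let $a$ be the neighbour of $z_P$ in $T$ that belongs to $S$.
The set $S$ defines a minimum $a$--$z_P$ cut, and $S\cup K$ also separates $a$ from $z_P$.
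By the submodularity of cuts, $w(\partial(K\cap S))\le w(\partial K)$.
Moreover, $K\cap S$ lies in $P\cap S$, which is a piece of the next level.
We continue with $K\cap S$, and the claim follows by induction.

Apply the claim to the members of a family of deficit $\dfc(w)$.
The resulting sets are disjoint, and each contains the centroid of its piece, so their pieces are distinct.
Those of some level have total deficit at least $\dfc(w)/L$.
It is therefore enough to compute, for every piece $P$, an odd set $K\subseteq P\setminus\{r\}$ that minimizes $w(\partial K)$, if there is one.
At each level we keep the sets with $w(\partial K)<1$, and we output the best level.

All the pieces of one level can be treated together.
Build a graph $H'$ on $r$ and the vertices of these pieces.
Keep the edges of $G$ that lie inside a piece.
For each vertex $v\ne r$ of a piece, replace all its other edges in $H$ by a single edge $vr$ with the same total weight, which is positive.
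This preserves $w(\partial K)$ for every subset $K$ of a piece with $r\notin K$.
Compute a Gomory--Hu tree $T'$ of $H'$, rooted at $r$.
In a connected graph with positive weights, both sides of a minimum cut between two vertices are connected.
So every proper rooted subtree of $T'$ is contained in a single piece.

Now fix a piece $P$, and let $Z$ consist of the vertices $v\in P\setminus\{r\}$ with $b_v$ odd.
If $Z$ is empty, then $P$ contains no odd set.
Otherwise, add $r$ to $Z$ if this is needed to make $|Z|$ even.
By Lemma~\ref{lem:gh}(ii), a minimum cut that splits $Z$ in two odd parts is given by a proper rooted subtree of $T'$.
This subtree meets $P$, so it lies in $P$, and it is an odd set.
It is thus an optimal choice for $P$.
One traversal of $T'$ finds the best odd subtree for all the pieces.
In total, we have computed at most $L+1$ Gomory--Hu trees, on graphs with $\cO(m)$ edges.
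\end{proof}

\subsection*{Rounding a point of small defect}

Here we use again that an odd cut only depends on its first unit.
Everything else can be moved or frozen without increasing the defect.

\begin{lemma}\label{lem:round}
Let $x\in Q_\tau$ be $N$-integral, with $N$ polynomially bounded.
In $\cO(m\sqrt n)$ time, we can compute a $b$-matching of size at least $\tau-\dfc(x)/2$.
\end{lemma}

\begin{proof}
Let $u\le x$ be given by Lemma~\ref{lem:sparse}(i) on $H$, so that $u(E(H))\le n$.
Lift $x-u$ to the double cover, apply Lemma~\ref{lem:sparse}(ii), and project the result.
We obtain a vector $w\ge0$ with the same degrees as $x-u$, and with at most $2n+1$ nonzero entries.
Then $x'=u+w$ belongs to $Q_\tau$.
Since $x'(\partial K)\ge\min\{1,x(\partial K)\}$ for all $K$, we have $\dfc(x')\le\dfc(x)$.

For every edge $e$ of $H$, let $z_e=\max\{0,\lfloor x'_e\rfloor-1\}$ and $x''_e=x'_e-z_e$.
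Then $0\le x''_e<2$, and $x''_e\ge1$ whenever $z_e>0$.
For $v\in V$, let $b''_v=x''(\partial\{v\})=b_v-z(\partial\{v\})$, which is a nonnegative integer.
We have $x''_e\le u_e$ outside the support of $w$, and so $\|b''\|_1\le2\,(n+2(2n+1))=\cO(n)$.
By Lemma~\ref{lem:gk}(ii), we can compute a maximum $b''$-matching of $G$ in $\cO(m\sqrt n)$ time.
Adding the restriction of $z$ to $E$ gives a $b$-matching.
Since $z(E)+x''(E)=\tau$, it remains to prove that $\nu(G,b'')\ge x''(E)-\dfc(x')/2$.

Let $A$ attain the minimum in Lemma~\ref{lem:tb} for $b''$.
Let $K$ range over the components of $G-A$ with at least two vertices.
We have
\[
x''(E)\ \le\ b''(A)+\sum_Kx''(E[K])\ =\ b''(A)+\sum_K\frac{b''(K)-x''(\partial K)}2.
\]
The term of $K$ exceeds $\lfloor b''(K)/2\rfloor$ only if $b''(K)$ is odd and $x''(\partial K)<1$.
The excess is then $(1-x''(\partial K))/2$.
In that case $z$ vanishes on $\partial K$.
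Consequently $x''(\partial K)=x'(\partial K)$, and $b(K)=b''(K)+2z(E[K])$ is odd.
These components thus form a deficient family for $x'$, and $x''(E)\le\nu(G,b'')+\dfc(x')/2$.
\end{proof}

\subsection*{Reducing the capacities}

The following is the usual proximity argument (compare~\cite{Ans87,GoK04}), arranged so that it preserves the odd sets.

\begin{lemma}\label{lem:reduce}
With one maximum flow and $\cO(m)$ additional time, we can compute $z\in\mathbb N^E$ and $b':V\to\mathbb N$ with the following properties.
For all $v$, we have $b'_v\le(2m+1)n$ and $b'_v\equiv b_v\pmod2$.
Adding $z$ to any maximum $b'$-matching gives a maximum $b$-matching.
\end{lemma}

\begin{proof}
Compute an integral maximum flow on the double cover of $G$, where $v'$ can send and $v''$ can receive at most $b_v$ units.
Its projection is a fractional $b$-matching of size at least $\nu$.
Rounding down every entry gives a $b$-matching $x^0$ of size at least $\nu-m$.
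By Lemma~\ref{lem:gk}(i), applied at most $m$ times, there exists a maximum $b$-matching $x^*$ such that $x^*_e\ge x^0_e-2m$ for all $e$, and $\deg_{x^*}(v)\le\deg_{x^0}(v)+2m$ for all $v$.

Let $z_e$ be the largest even integer that is at most $\max\{0,x^0_e-2m\}$.
Let $\beta_v$ be the largest integer that is at most $\min\{b_v,\deg_{x^0}(v)+2m+1\}$ and has the parity of $b_v$.
Then $z\le x^*$ and $\deg_{x^*}(v)\le\beta_v\le b_v$.
We set $b'_v=\beta_v-\deg_z(v)$.
It has the required parity, and the required size because $x^0_e-z_e\le2m+1$.
Finally, $x^*-z$ is a $b'$-matching, and adding $z$ to any $b'$-matching gives a $b$-matching.
\end{proof}

\subsection*{Main result}

We first obtain an approximate test for the capacity of the marker vertex.

\begin{proposition}\label{prop:test}
Suppose that $\|b\|_1$ is polynomially bounded, and let $\tau\ge0$ and $2\le\Gamma\le n$ be integers.
In time $m^{1+o(1)}\cdot(\rho n/\Gamma^2+\sqrt n)$, we can either conclude correctly that $\tau>\nu$, or compute a $b$-matching of size at least $\tau-L\Gamma$.
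\end{proposition}

\begin{proof}
We check with Lemma~\ref{lem:flow} whether $Q_\tau$ is empty, in which case $\tau>\nu$.
Otherwise we set $p=0$, and we run at most $J+1$ rounds of the following form.
\begin{itemize}
\item Compute a point $x$ that is good for $p$ (Lemma~\ref{lem:good}).
\item Compute a deficient family $\cK$ for $x$ (Lemma~\ref{lem:separate}).
\item If the deficit of $\cK$ is less than $\Gamma$, round $x$ (Lemma~\ref{lem:round}), output the result and stop. Otherwise, perform the price update for $x$ and $\cK$.
\end{itemize}
If we stop, then $\dfc(x)\le L\Gamma+1$, so the output has size at least $\tau-(L\Gamma+1)/2\ge\tau-L\Gamma$.
If we perform $J+1$ updates, then $\tau>\nu$ by Proposition~\ref{prop:rounds}.
An update raises a price by at most $1/4$, so the prices remain polynomially bounded multiples of $\eta$.
Apart from the final rounding, each round takes $m^{1+o(1)}$ time, and $J=\cO(\rho n\log n/\Gamma^2)$.
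\end{proof}

\begin{theorem}\label{thm:main}
For every graph $G$ and all capacities $b$, \bm{} can be solved deterministically in time $m^{1+o(1)}\cdot(n^{2/3}+\log\|b\|_1)$.
More precisely, given $\rho$, the running time is
\[
m^{1+o(1)}\cdot\left((\rho n)^{1/3}+\sqrt n+\log\|b\|_1\right).
\]
\end{theorem}

\begin{proof}
We apply Lemma~\ref{lem:reduce}, in time $m^{1+o(1)}\log\|b\|_1$.
This does not change the odd sets, so $\rho$ remains valid.
From now on, $\|b\|_1$ is polynomially bounded.
Let $\Gamma=\max\{2,\lceil(\rho n)^{1/3}\rceil\}$.

We run a binary search on $\tau$.
It maintains integers $\tau^-<\tau^+$, with $\tau^+>\nu$, and a $b$-matching of size at least $\tau^--L\Gamma$.
Initially $\tau^-=0$, $\tau^+=\|b\|_1+1$, and the $b$-matching is empty.
While $\tau^+>\tau^-+1$, we apply Proposition~\ref{prop:test} to $\tau=\lfloor(\tau^-+\tau^+)/2\rfloor$.
If it concludes that $\tau>\nu$, we set $\tau^+=\tau$.
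Otherwise we set $\tau^-=\tau$ and keep its output.
There are $\cO(\log n)$ calls, each in time $m^{1+o(1)}\cdot((\rho n)^{1/3}+\sqrt n)$.

At the end we have $\nu\le\tau^-$, so our $b$-matching has size at least $\nu-L\Gamma$.
At most $L\Gamma+1$ applications of Lemma~\ref{lem:gk}(i) make it maximum, in $\cO(m\Gamma\log n)$ time.
The first bound of the theorem is the case $\rho=n$.
\end{proof}

\begin{corollary}\label{cor:cap}
{\sc Capacitated} \bm{} can be solved deterministically in time $m^{1+o(1)}\cdot((nm)^{1/3}+\log\|b\|_1)$.
\end{corollary}

\begin{proof}
We may assume that $c_e\le\|b\|_1$ for all $e$.
We use the standard subdivision (see~\cite[Chapter 32]{Sch03}).
Every edge $e=uv$ is replaced by a path $u,e_u,e_v,v$, and the two new vertices get capacity $c_e$.
A solution $x$ of the original instance gives weights $x_e,\ c_e-x_e,\ x_e$ on this path, for a total size of $x(E)+c(E)$.
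Conversely, given a solution of the new instance, let $x_e$ be the smaller of the weights of $ue_u$ and $e_vv$.
Then $x$ is feasible, and the path of $e$ has weight at most $c_e+x_e$.
So an optimal solution of the new instance yields one of the original instance.

The new graph has $\cO(m)$ vertices and edges.
A connected set that has at least two vertices and avoids $V$ is a pair $\{e_u,e_v\}$, which is not odd.
Hence we can take $\rho=n$ in Theorem~\ref{thm:main}.
The term $\sqrt m$ is at most $(nm)^{1/3}$, because $m\le n^2$.
\end{proof}

\section{Open questions}\label{sec:open}

We have shown that \bm{} with arbitrary capacities can be solved in time polynomially smaller than $nm$.
Our bound is not almost-linear, and we have no reason to think that the exponent $2/3$ is optimal.
It comes from the factor $(n/\Gamma)^2$ in Proposition~\ref{prop:rounds}.
A price update that converges in about $n/\Gamma$ rounds would give $m^{1+o(1)}\sqrt n$.
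On dense graphs, it is plausible that the method of~\cite{LLZ26} extends to large capacities.
The resulting bound $n^{2+o(1)}$ would be better than ours when $m$ is polynomially larger than $n^{4/3}$, but not on sparser graphs.

We also ask whether the $nm$ barrier can be broken when the edges have costs.
Our last step repairs a nearly optimal solution by a few augmentations.
With costs, this step would need an optimal dual solution, which the prices do not provide.

\begin{thebibliography}{99}
\small

\bibitem{AKL+25} A.~Abboud, R.~Kyng, J.~Li, D.~Panigrahi, M.~Probst Gutenberg, T.~Saranurak, W.~Yuan, and W.~Yuan. Deterministic almost-linear-time Gomory--Hu trees. In {\em FOCS}, 2025. arXiv:2507.20354.

\bibitem{AhG14} K.~J. Ahn and S.~Guha. Near linear time approximation schemes for uncapacitated and capacitated $b$-matching problems in nonbipartite graphs. In {\em SODA}, 2014. arXiv:1307.4355.

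\bibitem{Ans87} R.~P. Anstee. A polynomial algorithm for $b$-matchings: an alternative approach. {\em Inform. Process. Lett.}, 24, 1987.

\bibitem{AHK12} S.~Arora, E.~Hazan, and S.~Kale. The multiplicative weights update method: a meta-algorithm and applications. {\em Theory Comput.}, 8, 2012.

\bibitem{BCK+23} J.~van den Brand, L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, S.~Sachdeva, and A.~Sidford. A deterministic almost-linear time algorithm for minimum-cost flow. In {\em FOCS}, 2023.

\bibitem{CST25} J.~Chen, A.~Sidford, and T.-W. Tu. Entropy regularization and faster decremental matching in general graphs. In {\em SODA}, 2025.

\bibitem{CKL+22} L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, and S.~Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. In {\em FOCS}, 2022.

\bibitem{DuP18} G.~Ducoffe and A.~Popa. A quasi linear-time $b$-Matching algorithm on distance-hereditary graphs and bounded split-width graphs. arXiv:1804.09393, 2018.

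\bibitem{Gab83} H.~N. Gabow. An efficient reduction technique for degree-constrained subgraph and bidirected network flow problems. In {\em STOC}, 1983.

\bibitem{GaS13} H.~N. Gabow and P.~Sankowski. Algebraic algorithms for $b$-matching, shortest undirected paths, and $f$-factors. In {\em FOCS}, 2013.

\bibitem{GoK04} A.~V. Goldberg and A.~V. Karzanov. Maximum skew-symmetric flows and matchings. {\em Math. Program.}, 100:537--568, 2004.

\bibitem{GoR98} A.~V. Goldberg and S.~Rao. Beyond the flow decomposition barrier. {\em J. ACM}, 45, 1998.

\bibitem{HoS90} D.~S. Hochbaum and J.~G. Shanthikumar. Convex separable optimization is not much harder than linear optimization. {\em J. ACM}, 37, 1990.

\bibitem{LLZ26} G.~Z. Li, J.~Li, and J.~Zhang. Maximum cardinality matching in $n^{2+o(1)}$ time. arXiv:2610.40591, 2026.

\bibitem{MiV80} S.~Micali and V.~V. Vazirani. An $O(\sqrt{|V|}\cdot|E|)$ algorithm for finding maximum matching in general graphs. In {\em FOCS}, 1980.

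\bibitem{NaI92} H.~Nagamochi and T.~Ibaraki. Computing edge-connectivity in multigraphs and capacitated graphs. {\em SIAM J. Discrete Math.}, 5, 1992.

\bibitem{OAI26} OpenAI. Almost-linear-time maximum-cardinality matching in general graphs. Preprint, \url{github.com/openai/math}, 2026.

\bibitem{PaR82} M.~W. Padberg and M.~R. Rao. Odd minimum cut-sets and $b$-matchings. {\em Math. Oper. Res.}, 7, 1982.

\bibitem{Sch03} A.~Schrijver. {\em Combinatorial Optimization: Polyhedra and Efficiency}. Springer, 2003.

\bibitem{SlT83} D.~D. Sleator and R.~E. Tarjan. A data structure for dynamic trees. {\em J. Comput. System Sci.}, 26, 1983.

\end{thebibliography}

\end{document}
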